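\documentclass[12pt,oneside,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Hit}{\operatorname{Hit}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\bnu}{\boldsymbol\nu}
\newcommand{\G}{\mathcal G}
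\newcommand{\p}{\mathsf p}
\newcommand{\E}{\mathsf E}

\begin{document}
\title{Convex elliptic structures and the Hitchin component}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We introduce convex elliptic structures on a closed surface and prove that their moduli space is the $\PSL_n(\R)$-Hitchin component for every $n\ge2$. For odd $n$ they are equivariant surfaces in $\RP^{n-1}$, and the result extends the Choi--Goldman theorem from $n=3$. We deduce a flatness theorem in every rank in which existence and uniqueness both hold and positivity never degenerates.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a closed oriented surface $\Sigma$ of genus at least $2$, with fundamental group $\Gamma$. In \cite{Hit}, Hitchin used Higgs bundles to find a contractible component $\Hit_n(\Sigma)$ of the $\PSL_n(\R)$-character variety, which for $n=2$ is Teichm\"uller space. He pointed out that his method does not reveal the geometric meaning of this component. This led to the following problem, which we state as in \cite{Tho}.

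\begin{question}\label{q}
Is there a geometric structure on $\Sigma$ whose moduli space is $\Hit_n(\Sigma)$?
\end{question}

For $n=3$, Goldman \cite{Gol} and Choi--Goldman \cite{CG} showed that convex projective structures give the answer. For $n=4$, Guichard and Wienhard \cite{GW1} found a class of projective structures on the unit tangent bundle. For general $n$, Labourie \cite{Lab} and Guichard \cite{Gui} characterized Hitchin representations by curves at infinity, and Guichard--Wienhard \cite{GW2} realized them as holonomies of structures on manifolds of higher dimension; see also \cite{ADL}. Characterizations by equivariant maps of the surface are known for maximal representations \cite{CTT,Dav}. Rungi and Tamburelli \cite{RT}, who treat the cyclic case, observe that for odd $n\ge5$ no description of Hitchin representations by convex structures or equivariant surfaces is known.

Fock and Thomas \cite{FT} proposed higher complex structures as an answer in every rank, and Nolte \cite{Nol} confirmed this for $n=3$. Kydonakis, Reid and Thomas \cite{KRT} approached the general case through their main flatness conjecture for Fock bundles. Chatzimarkou \cite{Cha} disproved that conjecture for all $n\ge3$. She showed that along a ray of cyclic Higgs bundles positivity is lost at a finite wall, and that existence or uniqueness must then fail.

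In this paper we answer Question \ref{q} in every rank with a different structure. For $n=2m+1$, a \emph{convex elliptic structure} is a complex structure on $\Sigma$ together with an equivariant map $[v]:\widetilde\Sigma\to\RP^{n-1}$ such that
\begin{enumerate}[label=\roman*)]
\item $\partial\bar\partial v$ is a linear combination of $v$, $\partial v$ and $\bar\partial v$;
\item the Wronskian $\det(\bar\partial^mv,\dots,\bar\partial v,v,\partial v,\dots,\partial^mv)$ vanishes nowhere;
\item the image is bounded in an affine chart.
\end{enumerate}
For $n=3$ the first condition is vacuous, and $[v]$ is the developing map of a convex projective structure. For odd $n\ge5$ the complex structure is determined by $[v]$. For even $n$ the map $v$ is a spinor and i) is a Dirac equation (Definition \ref{even}). Two structures are \emph{Darboux equivalent} if a differential operator on $\Sigma$ carries the coordinate functions of one onto those of the other. This plays the role of the higher diffeomorphisms of \cite{FT}; compare \cite{Tho}. The equation in i), suitably normalized, is the \emph{parameter} of the structure. It ranges over a contractible space $\mathcal P_n$.

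Our approach uses potential theory in place of harmonic metrics. By iii) and a theorem of Ancona, $v$ is the integral of a Martin kernel against a vector-valued measure on the circle at infinity. We multiply this measure by a positive function $W$. The new surface is not equivariant, but it is asymptotic to the old one, so its Wronskian has no zeros near infinity. The logarithm of a Wronskian is superharmonic up to a controlled error, so no zero can appear in the interior either. Concentrating $W$ at $n$ points then shows that the density of the measure is a hyperconvex curve. In the other direction, $v$ is a principal eigenfunction of a linear operator, and its Wronskian is the integral of a product of two determinants of constant sign. Writing $\mathcal E_n(\Sigma)$ for the space of structures, we obtain the following

\begin{theorem}\label{main}
Let $n\ge2$.
\begin{enumerate}[label=\roman*)]
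\item The holonomy of every convex elliptic structure of rank $n$ is a Hitchin representation.
\item For every Hitchin representation and every parameter there is exactly one convex elliptic structure with this holonomy and this parameter. The resulting bijection $\mathcal E_n(\Sigma)\to\Hit_n(\Sigma)\times\mathcal P_n$ is a homeomorphism.
\item Holonomy induces a mapping class group equivariant homeomorphism from the space of Darboux equivalence classes onto $\Hit_n(\Sigma)$. Every class is contractible.
\end{enumerate}
\end{theorem}

For $n=5$ the local conditions are open, and the theorem takes an elementary form.

\begin{corollary}\label{five}
A representation $\Gamma\to\PSL_5(\R)$ is Hitchin if and only if it admits an equivariant immersion $\widetilde\Sigma\to\RP^4$, bounded in an affine chart, such that the equation of every tangent hyperplane has a nondegenerate saddle at the point of tangency.
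\end{corollary}

Theorem \ref{main} also yields a flatness theorem with the features that fail in \cite{Cha}. In Section \ref{flat} we attach a 3-term connection to a hyperbolic metric, a constant $a\ge0$ and smooth $k$-differentials $c_1,\dots,c_n$. With $c_0=1$, and with $\E_-$ the operator $\bar\partial$ written in unit frames, this connection is flat if and only if
\begin{equation}\label{flateq}
\E_-c_k+(a+k-1)\,c_{k-1}=(a+n)\,c_n\,\bar c_{n+1-k},\qquad 1\le k\le n.
\end{equation}
A solution is \emph{convex} if its monodromy is unimodular and the analogue of iii) holds.

\begin{theorem}\label{flatness}
For every $n\ge2$ and every hyperbolic metric on $\Sigma$, monodromy is a bijection from the convex solutions of \eqref{flateq} onto $\Hit_n(\Sigma)$. For every convex solution, at every point of $\Sigma$, all roots of $T^n+c_1T^{n-1}+\dots+c_n$ lie in the open unit disc.
\end{theorem}

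We make the scope of these results explicit. We do not identify our moduli space with that of higher complex structures, and the connections of Theorem \ref{flatness} do not come from Fock bundles. Condition iii) is global, as it is for convex projective structures. In even rank we only treat the Dirac operator of a hyperbolic metric, whereas in odd rank the elliptic operator is arbitrary.

The method has classical models. These are the theorems of Rad\'o--Kneser--Choquet and Lewy on planar harmonic maps \cite{Dur} and the theory of Chebyshev systems \cite{KS}. The identity behind Lemma \ref{minimum} is a form of Darboux's identity for the two-dimensional Toda lattice. A related link between nonvanishing Wronskians and total positivity appears in the work of Kodama and Williams on KP solitons \cite{KW}.

\section{Preliminaries}

\subsection{Basic geometric notions}
Let $V=\R^n$ and $m=(n-1)/2$. We regard $\Hit_n(\Sigma)$ as the space of Hitchin representations modulo conjugation by $\PGL_n(\R)$.

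A complex structure $J$ on $\Sigma$ identifies $\widetilde\Sigma$ with the upper half-plane $\HH$, and $\partial\Gamma$ with $\RP^1$. We write $y=\im z$, $o=i$ and $\Delta=4y^2\partial\bar\partial$. We fix a spin structure on $\Sigma$, so that the holonomy of the hyperbolic metric lifts to $\rho_J:\Gamma\to\SL_2(\R)$. For $s\in\RP^1$ let $\eta(s)=(p,q)$ be a unit vector spanning $s$, with $q>0$ when $s\ne\infty$. The Poisson kernel is
\[
P(z,s)=\frac{y}{|p-qz|^2}.
\]

We use the following standard facts. The action of $\Gamma$ on $\partial\Gamma$ is minimal, and any non-dense arc can be moved into any open arc. If $\gamma_ko\to s$, then a subsequence of $\gamma_k$ converges to $s$ pointwise on the complement of one point of $\partial\Gamma$.

A continuous curve $\xi:\partial\Gamma\to\PP(V)$ is \emph{hyperconvex} if it maps any $n$ distinct points to linearly independent lines.

\begin{theorem}[Labourie \cite{Lab}, Guichard \cite{Gui}]\label{LG}
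A representation $\rho:\Gamma\to\PSL_n(\R)$ is Hitchin if and only if it admits an equivariant hyperconvex curve $\xi$. In that case, for each $s$ some hyperplane meets the curve only at $\xi(s)$, and $\xi$ depends continuously on $\rho$.
\end{theorem}

The hyperplane is the osculating one. For the continuity see \cite[Theorem 5.13]{GW2}.

\begin{lemma}\label{rankone}
Let $\hat\rho$ be a representation of $\Gamma$ on $\hat V$, and let $\zeta:\partial\Gamma\to\PP(\hat V)$ be a continuous equivariant curve spanning $\hat V$. If $\gamma_ko\to s$, then every limit $A$ of $\hat\rho(\gamma_k)/\|\hat\rho(\gamma_k)\|$ has image $\zeta(s)$. In particular, such a curve is unique.
\end{lemma}

\begin{proof}
Along a subsequence, $\gamma_kt\to s$ for all $t$ but one. So $A\zeta(t)\subset\zeta(s)$ for these $t$, and by continuity for all $t$. These lines span $\hat V$, and $A\neq0$.
\end{proof}

\subsection{Convex elliptic structures and their properties}

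\begin{definition}\label{odd}
Let $n\ge3$ be odd. A convex elliptic structure of rank $n$ is a complex structure $J$ and a smooth map $[v]:\HH\to\PP(V)$, equivariant for a representation $\Gamma\to\PGL(V)$, such that at every point
\begin{enumerate}[label=\roman*)]
\item $\partial\bar\partial v$ lies in the span of $v,\partial v,\bar\partial v$;
\item $v,\partial v,\dots,\partial^mv,\bar\partial v,\dots,\bar\partial^mv$ form a basis of $V\otimes\C$;
\end{enumerate}
and such that
\begin{enumerate}[label=\roman*),start=3]
\item the image of $[v]$ is relatively compact in an affine chart.
\end{enumerate}
\end{definition}

Call a cone \emph{proper} if it is closed, convex and contains no line. By iii), a lift $v$ generates a proper cone. The holonomy has a unique lift $\rho:\Gamma\to\GL(V)$ that preserves this cone and has $|\det\rho|=1$, and we choose $v$ to be $\rho$-equivariant. By i) and ii), $v$ satisfies
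\begin{equation}\label{laplace}
(\Delta+B+U)v=\lambda v
\end{equation}
for a unique vector field $B$ on $\Sigma$, function $U$ of mean zero and constant $\lambda$. Replacing $v$ by $e^\phi v$, with $\phi$ a function on $\Sigma$, replaces $B$ by $B-2\nabla\phi$. So we may require $\operatorname{div}B=0$, and this fixes $v$ up to a constant. The \emph{parameter} of the structure is $\p=(J,B,U)$, and $\mathcal P_n$ is the space of all such triples.

\begin{definition}\label{even}
Let $n\ge2$ be even. A convex elliptic structure of rank $n$ is a complex structure $J$ and a smooth map $v:\HH\to V\otimes\C$ with the following properties. For some $\rho:\Gamma\to\SL(V)$ we have $v(\gamma z)=(cz+d)\rho(\gamma)v(z)$, where $(c,d)$ is the second row of $\rho_J(\gamma)$, and
\begin{enumerate}[label=\roman*)]
\item $2y\,\bar\partial v=i\kappa\bar v$ for a constant $\kappa>0$;
\item $v,\partial v,\dots,\partial^{n/2-1}v$ and their conjugates form a basis of $V\otimes\C$ at every point;
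\item the image of $u=\im\big(v\otimes(z,1)\big)$ in $\PP(V\otimes\R^2)$ is relatively compact in an affine chart.
\end{enumerate}
\end{definition}

Thus $v\,dz^{1/2}$ is an eigenspinor of the Dirac operator. A change of spin structure multiplies $\rho_J$ and $\rho$ by the same sign character and does not affect $v$. The \emph{parameter} is $\p=J$, and $\mathcal P_n$ is the space of complex structures. The map $u=(u_1,u_2)$ is equivariant for $\hat\rho=\rho\otimes\rho_J$, and
\begin{equation}\label{uv}
v=(u_1-\bar zu_2)/y.
\end{equation}
Differentiating i) gives $\Delta v=\kappa^2v-\kappa\bar v$ and $\Delta(zv)=\kappa^2zv-\kappa\overline{zv}$. Hence $\Delta u=\kappa(\kappa+1)u$.

To treat both parities together, we put $u=v$ and $\hat\rho=\rho$ for odd $n$, and $B=U=0$ for even $n$. Then in both cases $u$ takes values in an invariant proper cone and
\[
L_\p u=\lambda u,\qquad L_\p:=\Delta+B+U .
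\]
The space $\mathcal P_n$ is contractible: scale $B$ and $U$ to zero, and then contract the space of complex structures.

For $j\in m+\mathbb Z$ with $j\ge0$ put $v_j=\partial^{\lfloor j\rfloor}v$ and $v_{-j}=\bar v_j$. We use the same notation for every solution of the equation satisfied by $v$. The \emph{Wronskian} is
\[
\tau[v]=\det(v_{-m},v_{-m+1},\dots,v_m).
\]
Depending on $n$, it is always real or always purely imaginary, so we may speak of its sign. By the equation, $\tau[v](z)=0$ if and only if for some nonzero $w\in V^*$ all derivatives of $w(v)$ of order at most $\lfloor m\rfloor$ vanish at $z$. In particular this condition does not depend on the coordinate.

Let $\mathcal E_n(\Sigma)$ be the space of convex elliptic structures modulo $\GL(V)$, with the $C^\infty_{\rm loc}$ topology. The functions $w(v)$, $w\in V^*$, form a local system of functions or spinors on $\Sigma$. Two structures are \emph{Darboux equivalent} if a real-linear differential operator on $\Sigma$ maps one local system isomorphically onto the other.

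\subsection{Positive solutions and the Martin kernel}
Let $L$ be the sum of $\Delta$, a vector field and a function, all smooth and $\Gamma$-invariant. We call $L$ \emph{coercive} if for some $\varepsilon>0$ the operator $L+\varepsilon$ annihilates a positive function on $\HH$.

\begin{theorem}[Ancona \cite{Anc}]\label{ancona}
If $L$ is coercive, there is a positive continuous kernel $M(z,s)$ on $\HH\times\partial\Gamma$, with $M(o,s)=1$, such that $\mu\mapsto\int M(\cdot,s)\,d\mu(s)$ is a bijection from finite positive Borel measures on $\partial\Gamma$ onto nonnegative solutions of $LF=0$. It satisfies $M(\gamma z,\gamma s)=M(z,s)M(\gamma o,\gamma s)$.
\end{theorem}

The operator $\Delta-\sigma(\sigma-1)$ with $\sigma>1$ is coercive, and its kernel is $M=P^\sigma$.

A \emph{positive solution} of $L$ is a map $u:\HH\to\hat V$ with $Lu=0$ that is equivariant for a linear representation $\hat\rho$, spans $\hat V$, and takes values in an invariant proper cone $C$. By the strong maximum principle, $w(u)>0$ for every nonzero $w$ in the dual cone $C^*$. So $u$ takes values in the interior of $C$.

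\begin{lemma}\label{coercive}
If $L$ has a positive solution with $N=\dim\hat V\ge2$, then $L$ is coercive. If moreover $L=\Delta-\lambda$, then $\lambda>0$.
\end{lemma}

\begin{proof}
We use Vinberg's characteristic function \cite{Vin} and put $\phi=\big(\int_{C^*}e^{-w(u)}dw\big)^{-1/N}$. Then $\phi\circ\gamma=|\det\hat\rho(\gamma)|^{1/N}\phi$. Up to a constant factor, $\phi^{-N}$ is the integral of $w(u)^{-N}$ over a compact base of $C^*$. Differentiating this integral gives
\[
L\phi=-(N+1)\,\phi\,\operatorname{Var}\big(\nabla\log w(u)\big),
\]
where the variance is taken for the probability measure on the base proportional to $w(u)^{-N}dw$. It is not identically zero, since $N\ge2$.

The operator $L'=\phi^{-1}L\phi$ descends to $\Sigma$, and $L'1\le0$ with strict inequality somewhere. So its positive principal eigenfunction $\psi$ satisfies $L'\psi=-\varepsilon\psi$ with $\varepsilon>0$, and $(L+\varepsilon)(\phi\psi)=0$. For the last claim, integrate $\lambda\ge\Delta\log\phi+|\nabla\log\phi|^2$ over $\Sigma$. This inequality is strict somewhere.
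\end{proof}

Hence for every convex elliptic structure, $u$ is a positive solution of the coercive operator $L_\p-\lambda$, with $\hat V$ the span of $u$. For a coercive operator $L$ we define
\[
k(z,s)=M(z,s)\quad(n\text{ odd}),\qquad k(z,s)=\frac{P(z,s)^\kappa}{p-qz}\quad(n\text{ even}),
\]
where in the even case $L=\Delta-\kappa(\kappa+1)$. The derivatives $k_j$ are formed like the $v_j$. They are continuous in $s\in\R$ and bounded for fixed $z$.

\begin{lemma}\label{chebyshev}
For every $z\in\HH$, the determinant $\det\big(k_j(z,s_i)\big)_{|j|\le m,\ 1\le i\le n}$ is nonzero when $s_1<\dots<s_n$ lie in $\R$. It therefore has constant sign on this set.
\end{lemma}

\begin{proof}
Let $n$ be even and write $s=p/q$. Then $\partial^lk$ is $k$ times a polynomial in $(s-z)^{-1}$ of degree exactly $l$. So, up to a positive factor, the $k_j$ span the same space as $(s-z)^{-l}$ and $(s-\bar z)^{-l}$ for $1\le l\le n/2$. This space consists of $|s-z|^{-n}$ times the polynomials of degree less than $n$, and the claim follows from Vandermonde's determinant.

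Let $n$ be odd and suppose that the determinant vanishes. Then a nonzero real combination $F=\sum a_iM(\cdot,s_i)$ vanishes at $z$ to some order $r\ge m+1$. This order is finite by unique continuation. The leading Taylor term of $F$ is harmonic, so there are $2r$ short segments issuing from $z$ on which $F$ has alternating signs. They lie in distinct nodal domains. Indeed, otherwise a Jordan curve through $z$ on which $F$ has one weak sign would enclose a segment of the other sign, against the maximum principle for $F/M(\cdot,s_1)$. So $F$ has nodal domains $\Omega_1,\dots,\Omega_{n+1}$.

Each $f_l=|F|\mathbf 1_{\Omega_l}$ is a subsolution bounded by $\sum|a_i|M(\cdot,s_i)$. Let $H_R$ solve the Dirichlet problem for $L$ on the disc of radius $R$ about $o$. Then $H_Rf_l$ increases to a nonzero solution $h_l\ge f_l$ with the same upper bound. By Theorem \ref{ancona}, $h_l$ is a combination of the $n$ functions $M(\cdot,s_i)$. Hence there is a nontrivial relation $\sum b_lh_l=0$. The $\Omega_l$ are disjoint, so
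\[
\sum|b_l|f_l=\Big|\sum b_l(h_l-f_l)\Big|\le\sum|b_l|(h_l-f_l).
\]
Apply $H_R$ and let $R\to\infty$. The right side tends to zero and the left side to $\sum|b_l|h_l>0$, a contradiction.
\end{proof}

\subsection{From positive solutions to boundary measures}
Let $u$ be a positive solution of a coercive operator. By Theorem \ref{ancona}, applied to $w(u)$ for $w\in C^*$, there is a unique $C$-valued measure $\bnu$ with $u(z)=\int M(z,s)\,d\bnu(s)$. The measures $\bnu_z=M(z,\cdot)\bnu$ satisfy
\begin{equation}\label{equiv}
\bnu_{\gamma z}=\hat\rho(\gamma)\,\gamma_*\bnu_z .
\end{equation}
Fix $w_0$ in the interior of $C^*$. Then $\bnu=\zeta\nu$, where $\nu=w_0(\bnu)$ and $\zeta$ is a Borel map to the compact set $C_1=C\cap\{w_0=1\}$. Let $\G\subset\partial\Gamma\times C_1$ be the support of the image of $\nu$ under $s\mapsto(s,\zeta(s))$. By \eqref{equiv}, $\G$ is invariant under $\Gamma$, which acts projectively on $C_1$.

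For a bounded Borel function $W$ on $\partial\Gamma$ put $u^W(z)=\int W\,d\bnu_z$. Then
\begin{equation}\label{equivW}
u^W(\gamma z)=\hat\rho(\gamma)\,u^{W\circ\gamma}(z).
\end{equation}

\begin{lemma}\label{boundary}
\begin{enumerate}[label=\roman*)]
\item The vectors of $\G$ over any nonempty open arc span $\hat V$.
\item The measure $\nu$ has no atoms.
\item Let $W$ be continuous. If $\gamma_ko\to s$, then $u^{W\circ\gamma_k}\to W(s)u$ in $C^\infty_{\rm loc}$. Moreover $w_0(u^W(z))/w_0(u(z))\to W(s)$ as $z\to s$.
\end{enumerate}
\end{lemma}

\begin{proof}
i) Let $\hat V_I$ be the span over $I$, so that $\hat V_{\gamma I}=\hat\rho(\gamma)\hat V_I$. Any non-dense open arc can be moved into any other, so all these spaces have the same dimension. Nested arcs then give the same space, so $\hat V_I$ does not depend on $I$. It contains every $u(z)$, so it is $\hat V$.

ii) Let $F=w_0(u)$ and suppose that $\nu(\{s\})=b>0$. By uniqueness in Theorem \ref{ancona}, $\inf F/M(\cdot,s)=b$. So there are points $z_k$ such that the probability measures $w_0(\bnu_{z_k})/F(z_k)$ have an atom whose mass tends to $1$. Write $z_k=\gamma_kz_k'$ with $z_k'\to z'$, passing to a subsequence, and put
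\begin{equation}\label{wk}
w_k=w_0\circ\hat\rho(\gamma_k)/F(z_k)\in C^* .
\end{equation}
Since $w_k(u(z_k'))=1$ and $u(z')$ is interior to $C$, a subsequence converges to some $w\ne0$. By \eqref{equiv}, $w(\bnu_{z'})=\lim w_k(\bnu_{z_k'})$ is a Dirac mass. So $w$ vanishes on $\G$ over an arc, contradicting i).

iii) Every subsequence has a further subsequence along which $W\circ\gamma_k\to W(s)$ off one point. By ii) and dominated convergence, $u^{W\circ\gamma_k}\to W(s)u$ locally uniformly, and hence smoothly by elliptic estimates. If $z_k=\gamma_kz'_k\to s$ with $z_k'$ bounded, the ratio at $z_k$ equals $w_k(u^{W\circ\gamma_k}(z_k'))$, with $w_k$ as in \eqref{wk}. The $w_k$ are bounded, so this tends to $W(s)$.
\end{proof}

\begin{lemma}\label{dirac}
Let $\hat V\subset V\otimes\R^2$ and $L=\Delta-\kappa(\kappa+1)$ with $\kappa>0$, and define $v$ by \eqref{uv}. Then $2y\bar\partial v=i\kappa\bar v$ if and only if $\zeta(s)\in V\otimes\eta(s)$ for $\nu$-almost every $s$.
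\end{lemma}

\begin{proof}
Here $M=P^{\kappa+1}$. Writing $\zeta=(\zeta_1,\zeta_2)$ and differentiating under the integral, we find
\[
2y\bar\partial v-i\kappa\bar v=2(\kappa+1)\int P^{\kappa+1}\,\frac{q\zeta_1-p\zeta_2}{p-q\bar z}\,d\nu .
\]
This proves one direction. For the other, tensor with $(\bar z,1)$ and take imaginary parts. Since $\im\big((\bar z,1)/(p-q\bar z)\big)=-P\eta$, we get $\int P^{\kappa+2}(q\zeta_1-p\zeta_2)\otimes\eta\,d\nu=0$. Uniqueness in Theorem \ref{ancona}, for the kernel $P^{\kappa+2}$, gives $q\zeta_1=p\zeta_2$ almost everywhere.
\end{proof}

We now write $\zeta=\xi$ for odd $n$ and $\zeta=\xi\otimes\eta$ for even $n$, so that $\xi$ is a nonzero vector in $V$. We do the same for the points of $\G$. The point $\infty$ has measure zero, so the solution $v^W$ corresponding to $u^W$ is
\[
v^W(z)=\int_\R k(z,s)\,W(s)\,\xi(s)\,d\nu(s).
\]
The Cauchy--Binet formula, in the integral form due to Andr\'eief, gives
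\begin{equation}\label{andreief}
\tau[v^W](z)=\int_{s_1<\dots<s_n}\det\big(k_j(z,s_i)\big)\,\det\big(\xi(s_1),\dots,\xi(s_n)\big)\prod_{i=1}^nW(s_i)\,d\nu(s_i).
\end{equation}

\section{Proof of the main theorem}

\subsection{A minimum principle for the Wronskian}
Fix an equation $\partial\bar\partial v=\alpha\,\partial v+\bar\alpha\,\bar\partial v+\beta v$ with $\beta$ real if $n$ is odd, or $\bar\partial v=\beta\bar v$ if $n$ is even. In the even case put $\alpha=0$.

\begin{lemma}\label{minimum}
For every closed disc $D\subset\HH$ there is $\delta_D>0$ with the following property. If $v$ is a solution, with values in $V$ or $V\otimes\C$ according to parity, and $\tau[v]$ has no zero in $D$, then
\[
\min_D|\tau[v]|\ge\delta_D\min_{\partial D}|\tau[v]| .
\]
\end{lemma}

\begin{proof}
Applying $\partial$ repeatedly to the equation gives, for $j>0$,
\begin{equation}\label{lower}
\bar\partial v_j=\alpha v_j+\sum_{-1\le i<j}b_{ji}v_i ,
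\end{equation}
with smooth coefficients that depend only on the equation. Also $\partial v_j=v_{j+1}$ for $j\ge0$, and the conjugate identities hold.

Put $\tau=\tau[v]$, and on $D$ write $v_{m+1}=\sum_{|j|\le m}r_jv_j$. The derivative $\partial\log|\tau|$ is the trace of $\partial$ in the frame $(v_j)$, so
\[
\partial\log|\tau|=r_m+m\bar\alpha .
\]
Now apply $\bar\partial$ to the expression for $v_{m+1}$ and compare coefficients of $v_m$. By \eqref{lower} the left side gives $\alpha r_m+b_{m+1,m}$. On the right side, the term $j=m$ gives $\bar\partial r_m+\alpha r_m$. The term $j=-m$ gives $|r_{-m}|^2$, because $\bar\partial v_{-m}=\bar v_{m+1}=\sum\bar r_jv_{-j}$. No other term contributes. Therefore
\[
\partial\bar\partial\log|\tau|=b_{m+1,m}+m\,\bar\partial\bar\alpha-|r_{-m}|^2\le\Lambda
\]
on $D$, with $\Lambda$ independent of $v$. So $\log|\tau|-\Lambda|z|^2$ is superharmonic, and the lemma follows.
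\end{proof}

\subsection{The holonomy is Hitchin}

\begin{proposition}\label{holonomy}
For a convex elliptic structure, $\G$ is the graph of a continuous map $\zeta$, and the corresponding curve $[\xi]:\partial\Gamma\to\PP(V)$ is equivariant and hyperconvex. Hence the holonomy is Hitchin, and $u$ takes values in the convex cone spanned by $\zeta(\partial\Gamma)$.
\end{proposition}

\begin{proof}
\emph{Step 1: if $W$ is continuous and positive, then $\tau[v^W]$ vanishes nowhere.}

Let $W_t=1-t+tW$ and $\tau_t=\tau[v^{W_t}]$ for $t\in[0,1]$. We claim that the zeros of all the $\tau_t$ lie in one compact set. If not, there are $t_k\to t$ and $z_k\to s\in\partial\Gamma$ with $\tau_{t_k}(z_k)=0$. We may write $z_k=\gamma_kz_k'$ with $z_k'\to z'$. By \eqref{equivW}, the Wronskian of $v^{W_{t_k}\circ\gamma_k}$ vanishes at $z_k'$. By Lemma \ref{boundary} these maps converge smoothly to $W_t(s)v$, whose Wronskian at $z'$ is nonzero. This proves the claim.

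Choose a closed disc $D$ containing all the zeros in its interior. The set of $t$ for which $\tau_t$ has no zero in $D$ is open and contains $0$. The functions $|\tau_t|$ have a common positive lower bound on $\partial D$, so this set is closed by Lemma \ref{minimum}. Hence it contains $t=1$.

\emph{Step 2: for one orientation of $V$, we have $\det(\xi_1,\dots,\xi_n)\ge0$ whenever the $\xi_i$ are vectors of $\G$ over real points $s_1<\dots<s_n$.}

By Step 1, $\tau[v^W](o)$ has constant sign on the convex set of positive continuous $W$. By approximation in $L^1(\nu)$, it has the same weak sign for every bounded Borel $W\ge0$. Let $A_i$ be the set of $s$ such that $(s,\zeta(s))$ lies in a small neighbourhood of the $i$-th point of $\G$. Then $\nu(A_i)>0$, and we take $W=\sum\mathbf 1_{A_i}/\nu(A_i)$. As the neighbourhoods shrink, $\tau[v^W](o)$ tends to
\[
\det\big(k_j(o,s_i)\big)\,\det(\xi_1,\dots,\xi_n).
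\]
Lemma \ref{chebyshev} gives the claim.

\emph{Step 3: the inequality of Step 2 is strict.}

The vectors $\xi$ of $\G$ over any open arc span $V$. Indeed, by Lemma \ref{boundary}, a functional $w\in V^*$ vanishing on them has $w(v)=0$, and so $w=0$ by condition ii).

Suppose that $\xi_1,\dots,\xi_r$, over $s_1<\dots<s_r$, form a minimal dependent family with $r\le n$. Then $r\ge2$ and $\sum a_i\xi_i=0$ with all $a_i\ne0$. Add $n-r+1\ge1$ vectors of $\G$, over new distinct points, which complete $\xi_2,\dots,\xi_r$ to a basis. These points can be chosen in any prescribed arcs. Let $D_1$ and $D_2$ be the determinants, in increasing order, of all the vectors except $\xi_1$ and except $\xi_2$ respectively. Both are nonzero, hence positive.

If no new point lies in $(s_1,s_2)$, then $D_2=-(a_2/a_1)D_1$. If exactly one does, then $D_2=(a_2/a_1)D_1$. Both choices are available, which is a contradiction.

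\emph{Step 4: $\G$ is a graph.}

By Lemma \ref{boundary} and compactness, $\G$ projects onto $\partial\Gamma$. By invariance it suffices to consider the fibre over a point $s\in\R$. By Step 3 and Cramer's rule, $n+1$ vectors $\xi_i$ over increasing points satisfy a linear relation whose coefficients alternate in sign. So no $w\in V^*$ alternates strictly in sign on them.

It follows that the vectors of $\G$ over $t$ have a single limit $\zeta_-$ as $t\uparrow s$. Indeed, two distinct limits would give two independent vectors of $V$, and a functional with opposite signs on them would change sign infinitely often. Likewise there is a single limit $\zeta_+$ as $t\downarrow s$. Since $\nu$ has no atoms, the fibre over $s$ is $\{\zeta_-,\zeta_+\}$.

Choose $\gamma_k$ with $\gamma_ko\to s$ within bounded distance of a geodesic ray. Passing to a subsequence, $\gamma_k^{-1}s\to b$ and $\gamma_k^{-1}o\to b'$ with $b\ne b'$, and $\hat\rho(\gamma_k)/\|\hat\rho(\gamma_k)\|\to A\ne0$ in $\operatorname{End}(\hat V)$. For $t$ in one component of $\partial\Gamma\setminus\{b,b'\}$ the points $\gamma_kt$ tend to $s$ from the left. For $t$ in the other they tend to $s$ from the right. So $A$ maps the vectors of $\G$ over the first arc into $\R\zeta_-$, and those over the second into $\R\zeta_+$. Each family spans $\hat V$, so $\zeta_-=\zeta_+$.

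A compact graph is the graph of a continuous map. Any $n$ points of $\partial\Gamma$ can be moved into $\R$ by an element of $\Gamma$, so $[\xi]$ is hyperconvex by Step 3. The holonomy is Hitchin by Theorem \ref{LG}. The last claim follows from $u=\int M\zeta\,d\nu$.
\end{proof}

\subsection{Existence and uniqueness}
Fix a Hitchin representation, with hyperconvex curve $\xi$, and a parameter $\p$. Consider the curve $\xi$ in $\PP(V)$ if $n$ is odd, and the curve $\xi\otimes\eta$ in $\PP(V\otimes\R^2)$ if $n$ is even. Let $\hat V$ be its span.

\subsubsection{The invariant cone}
The determinant of a continuous lift of $\xi$ has constant sign on increasing $n$-tuples within one period. Moving the first point once around the circle shows that the lift has monodromy $(-1)^{n-1}$. So in both cases our curve lifts to a closed curve $\zeta$ in $\hat V$.

By Theorem \ref{LG}, for each $s$ there is a functional that vanishes on $\zeta$ only at $s$. In the even case we take the tensor product of the functionals defining the hyperplane and the line $s$. After a choice of sign it is nonnegative on $\zeta$. The sum $w_0$ of two such functionals is positive on $\zeta$, and we normalize $w_0(\zeta)=1$. So $\zeta$ spans a proper cone $C$. For odd $n$ the existence of this cone is known \cite{DGK,Zim}.

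There is a unique linear lift $\rho$ of the representation with $|\det\rho|=1$ such that $\hat\rho$ preserves $C$. We view equivariant maps $\HH\to\hat V$ as sections of a flat bundle over $\Sigma$.

\subsubsection{The principal eigensection}

\begin{lemma}\label{eigen}
The operator $L_\p$ has a nonzero $C$-valued eigensection $u$. It is unique up to a positive factor, and it spans $\hat V$.
\end{lemma}

\begin{proof}
A partition of unity gives a smooth section $e$ with values in the interior of $C$. Choose $\Lambda$ so that $\Lambda e\pm L_\p e$ are also interior. We claim that if $(\Lambda-L_\p)h$ is $C$-valued, then so is $h$. Otherwise there is a least $t>0$ such that $h+te$ is $C$-valued. For some nonzero $w\in C^*$ the function $w(h+te)$ then attains the minimum value $0$. At that point $(\Lambda-L_\p)w(h+te)\le0$, whereas this quantity is positive.

So $\Lambda-L_\p$ is injective, and it is invertible because it has index zero. Its inverse $R$ is compact on continuous sections and preserves the cone of $C$-valued sections, which has nonempty interior. Since $Re-e/(2\Lambda)$ is $C$-valued, the spectral radius of $R$ is positive. By the Krein--Rutman theorem \cite{KR}, such an operator has an eigenvector in the cone. This gives $u\ne0$ with $L_\p u=\lambda u$.

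Every such eigensection spans $\hat V$. Indeed, its span is invariant and contains a nonzero vector $h=\sum a_i\zeta(t_i)$ with all $a_i>0$. A limit $A$ as in Lemma \ref{rankone} preserves $C$, and $A\zeta(t)\ne0$ for $t$ in an open arc. Choose $\gamma$ with $\gamma t_1$ in this arc. Then $A\hat\rho(\gamma)h$ is a nonzero multiple of $\zeta(s)$ lying in the span. By minimality the span contains the whole curve.

Now let $u'$ be another such eigensection, with eigenvalue $\lambda'$. We may assume $\lambda'\le\lambda$. Let $t$ be maximal such that $u'-tu$ is $C$-valued. For some nonzero $w\in C^*$, the function $w(u'-tu)$ is a nonnegative supersolution of $L_\p-\lambda$ with a zero. It vanishes identically by the strong maximum principle, so $\lambda'=\lambda$. Then $u'-tu$ is a $C$-valued eigensection that does not span $\hat V$, so it is zero.
\end{proof}

\begin{proposition}\label{existence}
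The eigensection $u$ defines a convex elliptic structure. It is the only one with the given holonomy and parameter.
\end{proposition}

\begin{proof}
By Lemmas \ref{eigen} and \ref{coercive}, $u$ is a positive solution of a coercive operator. For even $n$ we have $\lambda=\kappa(\kappa+1)$ with $\kappa>0$.

We first identify the boundary measure of $u$. Let $z_k=\gamma_kz_k'\to s$ with $z_k'\to z'$. A limit $A$ as in Lemma \ref{rankone} is nonzero and preserves $C$, so it does not annihilate the interior vector $u(z')$. Hence $u(z)/w_0(u(z))\to\zeta(s)$ as $z\to s$. Given $w\in\hat V^*$, put $W=w(\zeta)$. By Lemma \ref{boundary}, the function
\[
\big(w(u)-w_0(u^W)\big)/w_0(u)
\]
tends to zero at infinity. It solves an elliptic equation with no zeroth order term, so it vanishes. By uniqueness in Theorem \ref{ancona}, $w(\bnu)=W\nu$. Thus $\bnu=\zeta\nu$ for the continuous curve $\zeta$.

Condition i) now holds by construction for odd $n$, and by Lemma \ref{dirac} for even $n$. In \eqref{andreief} with $W=1$, both determinants are nonzero and of constant sign. The domain of integration has positive measure, since $\nu$ has no atoms. This gives ii), and iii) holds because $C$ is proper.

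Finally, consider any structure with the given holonomy and parameter. Its curve in Proposition \ref{holonomy} is $\xi$, by Lemma \ref{rankone}. So up to sign its map $u$ is a $C$-valued eigensection of $L_\p$, and Lemma \ref{eigen} applies.
\end{proof}

\subsection{The moduli space}

\begin{proof}[Proof of Theorem \ref{main}]
Part i) is Proposition \ref{holonomy}. By Proposition \ref{existence} the map in ii) is a bijection. It is continuous, because the holonomy and the parameter are read off from finitely many derivatives of $v$.

For the inverse, let $(\rho_k,\p_k)\to(\rho,\p)$. Identify the flat bundles with fibre $V$, or $V\otimes\R^2$, so that their connections converge smoothly. By Theorem \ref{LG} the cones converge. So there is a smooth section $e^*$ of the dual bundle such that $e^*(h)\ge|h|$ for every vector $h$ in the $k$-th cone, when $k$ is large. Pair the equation $L_{\p_k}u_k=\lambda_ku_k$ with $e^*$ and integrate by parts. This shows that the $\lambda_k$ are bounded. Normalize $\sup|u_k|=1$. By elliptic estimates, every subsequence has a smooth limit point, which is a nonzero $C$-valued eigensection of $L_\p$. By Lemma \ref{eigen} the whole sequence converges. This proves ii).

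Darboux equivalent structures have isomorphic local systems, so they have the same holonomy. Conversely, let $v$ and $v'$ have the same projective holonomy. Their linear holonomies then agree. Indeed, $\hat\rho(\gamma)$ acts by a positive scalar on $\zeta(s)$ when $s$ is a fixed point of $\gamma$, and the sign of the eigenvalues of $\rho_J(\gamma)$ does not depend on $J$. By condition ii), $v'=\sum_{|j|\le m}d_jv_j$ for unique smooth functions $d_j$. This expression is a real-linear differential operator applied to $v$, and by uniqueness it descends to $\Sigma$.

So the Darboux classes are the fibres of the holonomy map, and each is a copy of $\mathcal P_n$. Holonomy commutes with pullback by orientation-preserving diffeomorphisms. Part iii) now follows from ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{five}]
At a point of a surface in $\RP^4$, the Hessians of the equations of the tangent hyperplanes form a linear space of binary quadratic forms. The saddle condition says that this space is a plane whose nonzero elements are nondegenerate and indefinite. Such planes are exactly the spaces of trace-free forms of conformal structures. So the saddle condition is equivalent to conditions i) and ii) of Definition \ref{odd}, for a unique and hence invariant complex structure. Apply Theorem \ref{main}.
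\end{proof}

\section{A flatness theorem without a positivity wall}\label{flat}

\subsection{The 3-term connection}
Fix $J$, with canonical bundle $K$. We write a section of $K^j$ as $\psi\,y^{-j}dz^j$ and say that $\psi$ has weight $j$. Then $|\psi|$ is its hyperbolic norm. On weight $j$ the Maass operators are
\[
\E_+=(z-\bar z)\partial+j,\qquad \E_-=(\bar z-z)\bar\partial-j .
\]
They change the weight by $\pm1$, obey the Leibniz rule and satisfy $[\E_+,\E_-]=2j$.

Let $a\in\R$, put $\sigma=a+m+1$, and let $c_k$ have weight $k$ for $1\le k\le n$. For $\psi_j$ of weight $j$, with $|j|\le m$ and $\psi_{-j}=\bar\psi_j$, consider the system
\begin{equation}\label{system}
\E_\pm\psi_j=(\sigma\pm j)\psi_{j\pm1},\qquad\text{where}\quad \psi_{m+1}=\overline{\psi_{-m-1}}=-\sum_{k=1}^nc_k\psi_{m+1-k}.
\end{equation}
Its solutions are the parallel sections of a connection $D+\Phi+\bar\Phi$ on the real form of $\bigoplus_{|j|\le m}K^j$. Here $D$ is the Levi-Civita connection and $\Phi$ is a weighted companion matrix.

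The relation $[\E_+,\E_-]\psi_j=2j\psi_j$ holds identically for $|j|<m$. For $j=m$ it reads $\E_-\psi_{m+1}=a\psi_m$, and for $j=-m$ it is the conjugate of this. Comparing coefficients of $\psi_{m+1-k}$ shows that the connection is flat if and only if \eqref{flateq} holds.

For a flat connection, a basis of parallel sections gives maps $\psi_j:\HH\to V\otimes\C$. Put $v=\psi_0$ for odd $n$ and $v=y^{-1/2}\psi_{1/2}$ for even $n$. If $a\ge0$, then $v$ satisfies conditions i) and ii) of Definition \ref{odd} or \ref{even}, with $\Delta v=\sigma(\sigma-1)v$ or with $\kappa=\sigma-\frac12$ respectively. We call $(a,c)$ \emph{convex} if $a\ge0$, the monodromy has $|\det|=1$, and $v$ satisfies condition iii).

\subsection{Positivity}

\begin{proof}[Proof of Theorem \ref{flatness}]
A convex solution gives a convex elliptic structure with $B=U=0$, and this structure determines $(a,c)$. By Theorem \ref{main}, it remains to show that every such structure comes from a solution with $a\ge0$, and to locate the roots.

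Given the structure, define $\sigma>\frac12$ by $\lambda=\sigma(\sigma-1)$ or $\kappa=\sigma-\frac12$. Put
\[
\epsilon^{1/2}=\frac{p-q\bar z}{|p-qz|},\qquad \psi_j=\int P^\sigma\epsilon^j\,\xi\,d\nu\quad(j\in m+\mathbb Z).
\]
Differentiation gives $\E_\pm\psi_j=(\sigma\pm j)\psi_{j\pm1}$, and $v$ is recovered as above. The $\psi_j$ with $|j|\le m$ differ from the $v_j$ by an invertible triangular change, so they form a basis. Expanding $\psi_{m+1}$ in this basis defines $c_1,\dots,c_n$. The system \eqref{system} has a basis of solutions, so \eqref{flateq} holds with $a=\sigma-m-1$.

Fix $z$. Let $\chi(T)=T^n+c_1T^{n-1}+\dots+c_n$ and $\chi^*(T)=T^n\overline{\chi(1/\bar T)}$. The definition of the $c_k$ and its conjugate give
\begin{equation}\label{orth}
\int\epsilon^{-m-1}R(\epsilon)\,P^\sigma\xi\,d\nu=0\qquad\text{for }R=T\chi+\theta\chi^*,\quad|\theta|=1 .
\end{equation}
The roots of $R$ are nonzero and symmetric in the unit circle. We now argue as in the Hermite--Biehler theorem. Suppose that $\chi(T_0)=0$ with $|T_0|\ge1$.

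If $|T_0|>1$, then $|T\chi|-|\chi^*|$ is negative at $0$ and nonnegative at $1/\bar T_0$. So for a suitable $\theta$, the polynomial $R$ has a root $T_1$ in the open unit disc. If $|T_0|=1$, then $T\chi$ and $\chi^*$ both vanish at $T_0$ and have the same modulus on the circle. So for a suitable $\theta$, the point $T_1=T_0$ is a multiple root of $R$.

In both cases $R(\epsilon)=\epsilon\,|\epsilon-T_1|^2Q(\epsilon)$ on the unit circle, for a nonzero polynomial $Q$ of degree less than $n$. Put $W(s)=|\epsilon(z,s)-T_1|^2$. Then \eqref{orth} is a nontrivial linear relation at $z$ among the vectors $\psi_j$, $|j|\le m$, formed from $v^W$. So $\tau[v^W](z)=0$. This contradicts \eqref{andreief}, since $W>0$ almost everywhere and $\xi$ is hyperconvex. Hence all roots of $\chi$ lie in the open unit disc.

In particular $|c_n|<1$. Integrating \eqref{flateq} for $k=1$ gives
\begin{equation}\label{area}
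\frac1{\operatorname{Area}(\Sigma)}\int_\Sigma|c_n|^2\,dA=\frac a{a+n}.
\end{equation}
Since $a+n=\sigma+m>0$, it follows that $a\ge0$.
\end{proof}

\begin{remark}
If $a=0$, then \eqref{area} and \eqref{flateq} force $c=0$, and the monodromy is the Fuchsian representation determined by $J$. For any convex solution, the component $\psi=\psi_{-m}$ satisfies
\[
\E_-\psi=\sum_{k=1}^n\mu_k\E_+^{k-1}\psi,\qquad \E_+^n\psi=\sum_{k=1}^nt_k\E_+^{n-k}\psi,
\]
where $\mu_k$ and $t_k$ are constant multiples of $\bar c_k$ and $c_k$. This is the parabolic form of a flat connection that underlies higher complex structures \cite{BFK,Tho}. Theorem \ref{flatness} therefore puts every Hitchin representation in this form, globally and with a reality condition relating $t_k$ to $\mu_k$. We do not know whether the condition on the roots of $\chi$ by itself implies convexity.
\end{remark}

\end{document}
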